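\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\title{A linear bound on the asymptotic dimension\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{A}{Theorem A}
\newtheorem*{B}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\cC{{\mathcal C}}
\def\cY{{\mathcal Y}}
\def\Z{{\mathbb Z}}
\def\asdim{\operatorname{asdim}}
\def\vcd{\operatorname{vcd}}
\def\rk{\operatorname{rk}}
\def\Prob{\operatorname{Prob}}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be an orientable surface of genus $g$ with $p$ punctures and
complexity $\xi=3g+p-3\geq 1$. We prove that the asymptotic dimension of
$MCG(\Sigma)$ exceeds its virtual cohomological dimension by at most
$2\xi$. For a closed surface it therefore lies between $4g-5$ and
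$10g-11$, which determines its order of growth. The best previous upper
bound was quadratic. The proof uses a weak form of bounded
projections to convex hulls, resembling the one for axes used by Bestvina,
Bromberg and Fujiwara for stable commutator length.
\end{abstract}

\section{Introduction and statement of results}

Let $X$ be a metric space. An {\it $r$-chain} is a finite sequence of
points in which consecutive terms are at most $r$ apart. The {\it
asymptotic dimension} $\asdim X$ is the least $n$ such that, for every
$r$, the space $X$ is a union of $n+1$ sets in each of which the
$r$-chains have uniformly bounded diameter. This is a quasi-isometry
invariant, so it is defined for finitely generated groups. A general
reference is \cite{BD}.

Let $\Sigma$ be a connected orientable surface of genus $g$ with $p$
punctures, and assume that $\xi(\Sigma)=3g+p-3\geq 1$. The asymptotic
dimension of $MCG(\Sigma)$ is at least its virtual cohomological
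dimension \cite{Dr}, which Harer \cite{Harer} showed to be
\begin{equation}\label{harer}
v(\Sigma)=\begin{cases}
4g-5& p=0,\\ 4g+p-4& g,p>0,\\ p-3& g=0.\end{cases}
\end{equation}

Upper bounds have been harder to come by. Bell-Fujiwara \cite{BF} proved
that curve graphs have finite asymptotic dimension, and that
$\asdim MCG(\Sigma)=v(\Sigma)$ when $g\leq 2$. Finiteness in every genus
is a theorem of Bestvina-Bromberg-Fujiwara \cite{bbf}, whose bound is
exponential in $\xi$. Bestvina-Bromberg \cite{BB} then found a linear
bound for the curve graph, and Behrstock-Hagen-Sisto \cite{BHSasdim}
deduced a quadratic bound for $MCG(\Sigma)$. As far as we know, that bound
has not been improved. It has been asked whether $\asdim$ and $\vcd$
coincide for these groups (see \cite{BB,survey}), but even the order of
growth in the genus was unknown. In this paper we show that it is linear.

\begin{A}[Theorem \ref{main}]
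If $\xi(\Sigma)\geq 1$ then
$$\vcd MCG(\Sigma)\leq \asdim MCG(\Sigma)\leq \vcd MCG(\Sigma)+2\xi(\Sigma).$$
In particular, for the closed surface of genus $g\geq 2$,
$$4g-5\leq \asdim MCG(\Sigma)\leq 10g-11.$$
\end{A}

We do not decide whether $\asdim=\vcd$. The following consequences are
proved in Section \ref{consequences}.

\begin{B} Let $g\geq 2$.
\begin{itemize}
\item For any number of punctures,
$\asdim MCG(\Sigma)\leq \vcd MCG(\Sigma)+6g-6$.
\item The Torelli group ($g\geq 3$) and the handlebody group of the closed
surface of genus $g$ have asymptotic dimension between $2g-3$ and $10g-11$.
\end{itemize}
\end{B}

The argument has a parallel in the treatment of reducible mapping classes in
\cite{scl}. There the condition $WPD$ is relaxed to $WWPD$. Projections
to an axis are required to be bounded only outside a possibly large family
of parallel directions, and this family is tied to a subsurface. Motion
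supported in a subsurface has bounded projection to the curve graph of
anything not contained in it, and competing subsurfaces are sorted by
complexity.

Here the counterpart of the axis is a convex hull $H$ in the marking
graph. The projection to $H$ of a large ball far from $H$ is bounded,
except in the directions of a proper subsurface $F$. The directions inside
$F$ are handled by induction. In the remaining directions we average the
projection, and obtain a slowly varying map to a classifying space of the
smallest possible dimension. The averaging uses the finiteness theorem of
\cite{bbf}, which rests on the same hyperbolic graphs as \cite{scl}. The
subsurface $F$ varies from point to point, but at a given point the
competing choices are nested. Passing between them costs one dimension for
each step in the nesting, and these costs telescope. By contrast, the
induction in \cite{BHSasdim} pays for a curve graph at every level of
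complexity.

Several tools are borrowed. Hulls and gates come from \cite{BKMM,BHS2},
and Lemma \ref{proper} is a form of the bridge lemma of
\cite{quasiflats}. The exhaustion in Lemma \ref{height} is modeled on
normal balls in cube complexes, see \cite{SW}. Lemma \ref{grid} is the
Kolmogorov trick, as used in \cite{BDLM}. The final chain argument is a
variant of the finite union theorem \cite{BD}, applied to successively
finer covers as in Buyalo-Lebedeva \cite{BL}.

\medskip
{\it Convention.} Unless we say otherwise, constants depend only on
$\Sigma$. Their size is irrelevant, since only the number of sets in a
cover matters. Points of graphs are vertices, balls are closed, and
$\|\cdot\|$ is the $\ell^1$-norm.

\section{Review}

We collect the facts that will be needed and fix notation.

\subsection{Asymptotic dimension}

A family of spaces has $\asdim\leq n$ {\it uniformly} if, for each $r$,
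the bound on $r$-chains can be taken to be the same for all of them. We
write $\Prob(X)$ for the finitely supported probability measures on $X$.
The points of the support of a measure are its {\it atoms}.

\begin{prop}[see \cite{BD,hurewicz}]\label{facts}
\begin{enumerate}[(i)]
\item If $\asdim X\leq a$, then for all $s,\lambda>0$ there are $B$ and
$\phi:X\to\Prob(X)$ such that $\phi(x)$ has at most $a+1$ atoms, all
within $B$ of $x$, and $\|\phi(x)-\phi(x')\|\leq\lambda$ whenever
$d(x,x')\leq s$.
\item Asymptotic dimension does not increase on passing to subgroups. It
is subadditive for products and for extensions of groups.
\item (Hurewicz theorem) Let $X$ be a connected graph and $h:X\to\Z$ a
Lipschitz function. Suppose that for each $L$ the sets $h^{-1}[t,t+L]$,
$t\in\Z$, have $\asdim\leq n$ uniformly. Then $\asdim X\leq n+1$.
\end{enumerate}
\end{prop}

In (i) one takes a partition of unity subordinate to a cover of
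multiplicity $a+1$ with large Lebesgue number. The statement also holds
for pseudo-metrics.

We also need an elementary covering lemma. Fix a totally ordered set $I$.
A {\it weight} is a finitely supported function $u:I\to[0,1]$ of total
mass at most $1$. Its {\it breakpoints} are the partial sums
$\sum_{i\leq j}u(i)$ that lie in $(0,1)$. A weight with $a$ atoms has at
most $a$ breakpoints, and at most $a-1$ if it is a probability measure.
Let $\mathcal W_n$ be the space of triples of weights whose numbers of
breakpoints add up to at most $n$, with the $\ell^1$-metric.

\begin{lemma}\label{grid}
For all $n$ and $\eta>0$ there are $\lambda>0$ and a cover of
$\mathcal W_n$ by $n+1$ sets in each of which the $\lambda$-chains have
diameter at most $\eta$.
\end{lemma}

\begin{proof}
Choose an integer $q\geq 4(n+3)/\eta$ and put $\lambda=1/(2q(n+2))$. For
$c=1,\dots,n+1$ let $G_c=2c\lambda+\frac1q\Z$. These grids are at distance
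at least $2\lambda$ from each other and from $\{0,1\}$. The $c$-th set
consists of the triples whose breakpoints are all at distance at least
$\lambda$ from $G_c$. One breakpoint rules out at most one value of $c$,
so the sets cover.

Along a $\lambda$-chain in the $c$-th set, a partial sum over
$\{i\leq j\}$ or over $\{i<j\}$ moves by at most $\lambda$ at each step.
It stays at distance at least $\lambda$ from $G_c$, so it never crosses
$G_c$ and varies by at most $1/q$. Hence each coordinate varies by at most
$2/q$. A triple has at most $n+3$ atoms, so the chain has diameter at most
$4(n+3)/q$.
\end{proof}

\subsection{Subsurfaces}

A {\it domain} is an isotopy class of connected essential subsurfaces of
$\Sigma$ other than a pair of pants. We include $\Sigma$ itself and the
annuli about essential curves. The multicurve $\partial Y$ consists of the
essential boundary curves of $Y$, and is the core if $Y$ is an annulus. We
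say $Y$ is {\it nested} in $Z$, written $Y\sqsubseteq Z$, if $Y=Z$ or if
$Y$ is an essential non-peripheral subsurface of $Z$. Two distinct domains
are {\it orthogonal} if they can be made disjoint. A multicurve {\it cuts}
$Y$ if it cannot be isotoped off $Y$. We will often use the following:
\begin{equation}\label{cut}
\text{if $Y$ is neither nested in nor orthogonal to $Z$, then
$\partial Z$ cuts $Y$.}
\end{equation}

A {\it system} $F$ is a possibly empty set of pairwise orthogonal domains,
and $\partial F$ is the union of their boundaries. A domain is nested in
$F$ if it is nested in some member, and is orthogonal to $F$ if it is
orthogonal to every member. We write $F\sqsubseteq F'$ if all members of
$F$ are nested in $F'$. We call $F$ {\it proper} if $F\neq\{\Sigma\}$.

Let $F^\perp$ be the system consisting of the non-pants components of
$\Sigma-\partial F$ and the annuli about the curves of $\partial F$, with
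the members of $F$ omitted. A domain is orthogonal to $F$ exactly when it
is nested in $F^\perp$. So $F\sqsubseteq F'$ implies
$F'^\perp\sqsubseteq F^\perp$.

Any collection $\cY$ of domains {\it fills} a system, namely the smallest
system in which all of them are nested. To form it, group the members of
$\cY$ into the classes generated by non-orthogonality, and take the
subsurface filled by each class. A domain orthogonal to all members of
$\cY$ is orthogonal to this system.

A non-annular domain $Y$ is regarded as a punctured surface. Then $v(Y)$
is given by \eqref{harer}, and we define the {\it rank} $\rk Y=2\xi(Y)$.
For an annulus put $v(Y)=\rk Y=1$. Extend $v$ and $\rk$ additively to
systems.

\begin{lemma}\label{count}
\begin{enumerate}[(i)]
\item If $F\sqsubseteq F'$ and $F\neq F'$ then $\rk F<\rk F'$.
\item $v(F)+v(F^\perp)\leq v(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
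For (i) we may assume that $F'=\{Z\}$, that $F$ is nonempty and that
$Z\notin F$. Then $Z$ is not an annulus. Let $a$ be the number of annuli
in $F$, and let $e$ be the number of curves of $\partial F$ that are
non-peripheral in $Z$. We have $e\geq\max(a,1)$. Extending these curves to
a pants decomposition of $Z$ shows that $\xi(Z)\geq e+\sum\xi(Y)$, where
the sum is over the non-annular $Y\in F$. Thus
$\rk Z-\rk F\geq 2e-a>0$.

In (ii) the left side is the number of curves in $\partial F$ plus the sum
of $v$ over the components of $\Sigma-\partial F$, where $v=0$ for a pair
of pants. So it is enough to see that cutting along one curve lowers the
total of $v$ by at least $1$. After cutting a surface of type $(g,p)$ the
total is $4g+p-6+z$, where $z$ is the number of planar pieces. Here $z=0$
if $p=0$, $z\leq 1$ if $g,p>0$, and $z=2$ if $g=0$. Now compare with
\eqref{harer}.
\end{proof}

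For each homeomorphism type of non-annular domain $Y$, fix a torsion-free
subgroup $\Gamma_Y<MCG(Y)$ of finite index that has a finite classifying
complex of dimension $v(Y)$. Such subgroups exist by \cite{Harer,AM}. For
an annulus let $\Gamma_Y=\Z$. For a system let
$\Gamma_F=\prod_{Y\in F}\Gamma_Y$. Only finitely many groups arise in this
way, and $\Gamma_F$ has a finite simplicial classifying space of dimension
$v(F)$.

\subsection{Subsurface projections}

From now on $(X,d)$ is the marking graph of $\Sigma$, which is
quasi-isometric to $MCG(\Sigma)$. For a domain $Y$ let $\cC(Y)$ be its
curve graph and $\pi_Y:X\to\cC(Y)$ the subsurface projection. Put
$d_Y(x,x')=d_{\cC(Y)}(\pi_Yx,\pi_Yx')$, and let $[x,x']_Y$ denote any
geodesic from $\pi_Yx$ to $\pi_Yx'$. For a system $F$ let $d_F$ be the
pseudo-metric on $X$ obtained by projecting markings to the product of the
marking graphs of the members of $F$. For an annulus the factor is its
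curve graph. In particular $d_{\{\Sigma\}}=d$ and $d_\emptyset=0$.

There are a constant $E\geq 1$ and an increasing function $\theta$, with
$\theta(u)\geq u$, for which the following hold.
\begin{enumerate}[(M1)]
\item Each $\cC(Y)$ is $E$-hyperbolic and $d_Y\leq Ed$. A multicurve that
cuts $Y$ has projection of diameter at most $E$ in $\cC(Y)$.
\item If $\partial Z$ cuts $Y$ and $d_Z(x,x')>E$, then
$\pi_Y(\partial Z)$ is at distance at most $E$ from $[x,x']_Y$.
\item We have $d_F\leq Ed$, and $(X,d_F)$ is quasi-isometric to $\Gamma_F$
with uniform constants. If $d_F(x,x')\leq u$ then
$d_Y(x,x')\leq\theta(u)$ for all $Y\sqsubseteq F$. Conversely, if
$d_Y(x,x')\leq u$ for all $Y\sqsubseteq F$ then $d_F(x,x')\leq\theta(u)$.
\end{enumerate}
For (M1) see \cite{MM1,MM2}. Statement (M2) is the Bounded Geodesic Image
Theorem \cite{MM2} when $Z\sqsubseteq Y$, and follows from Behrstock's
inequality \cite{behrstock} otherwise. Statement (M3) follows from the
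distance formula \cite{MM2} and the properties of marking projections in
\cite[Section 2]{BM}.

\subsection{Hulls and gates}

By \cite[Sections 5 and 6]{BHS2} we may also assume the following. The
constant does not depend on the set $A$.
\begin{enumerate}[(M4)]
\item Every nonempty $A\subset X$ is contained in a set $H(A)$, its {\it
hull}, with these properties. For each $Y$, the set $\pi_Y(H(A))$ is
$E$-quasi-convex and lies within $E$ of the union of the geodesics with
endpoints in $\pi_Y(A)$. There is a map $\Pi:X\to H(A)$, the {\it gate},
such that for all $x$ and $Y$ the point $\pi_Y(\Pi x)$ is within $E$ of a
point of $\pi_Y(H(A))$ nearest to $\pi_Yx$.
\end{enumerate}
The usual estimate for projections to quasi-convex subsets of hyperbolic
spaces shows, after enlarging $E$, that whenever $d_Y(\Pi x,\Pi x')>E$,
\begin{equation}\label{gate}
d_Y(x,x')\geq d_Y(x,\Pi x)+d_Y(\Pi x,\Pi x')+d_Y(\Pi x',x')-E.
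\end{equation}
In particular $d_Y(\Pi x,\Pi x')\leq d_Y(x,x')+E$ in all cases. By (M1)
and (M3), the gate is therefore $\theta(2E)$-Lipschitz.

\section{Projections to hulls}

In this section we exhaust $X$ by hulls and prove the analogue of $WWPD$
for their gates. We then show how a classifying space reduces the number
of atoms of a measure.

\subsection{A height function}

Fix $o\in X$. Let $H_0=H(\{o\})$, and let $H_{t+1}$ be the hull of the
$1$-neighborhood of $H_t$. Write $\Pi_t$ for the gate to $H_t$, and define
$$h(x)=\min\{t\mid x\in H_t\}.$$

\begin{lemma}\label{height}
The function $h$ is $1$-Lipschitz, and $H_0$ is bounded. There is a
function $\rho$, independent of $t$, such that $d(x,\Pi_tx)\leq\rho(u)$
whenever $u\geq 0$ and $h(x)\leq t+u$.
\end{lemma}

\begin{proof}
The first assertion is clear, and the second follows from (M3) and (M4).
The $1$-neighborhood of $H_t$ projects into the $E$-neighborhood of the
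$E$-quasi-convex set $\pi_Y(H_t)$. By (M4) and hyperbolicity there is a
constant $C$ such that $\pi_Y(H_{t+1})$ lies within $C$ of $\pi_Y(H_t)$,
for all $Y$ and $t$. So if $h(x)\leq t+u$ then $d_Y(x,\Pi_tx)\leq Cu+E$
for all $Y$. Take $\rho(u)=\theta(Cu+E)$.
\end{proof}

\subsection{The parallel directions}

Let $H$ be a hull with gate $\Pi$. For $x\in X$ and an integer $b\geq 0$
put
$$\cY(x,b)=\{Y\mid d_Y(\Pi x_1,\Pi x_2)>4E\text{ for some }
x_1,x_2\in B(x,b)\},$$
and let $F(x,b)$ be the system filled by $\cY(x,b)$. Inclusion of balls
gives
\begin{equation}\label{monotone}
F(x,b)\sqsubseteq F(x',b')\quad\text{whenever}\quad b'\geq b+d(x,x').
\end{equation}

\begin{lemma}\label{proper}
For each $b$ there is $D(b)$, independent of $H$, such that $F(x,b)$ is
proper whenever $d(x,H)\geq D(b)$.
\end{lemma}

\begin{proof}
Put $M=2Eb+6E$ and $D(b)=\theta(M)+1$. By (M3) there is a domain $Z$ with
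$d_Z(x,\Pi x)>M$. We show that every $Y\in\cY(x,b)$ is orthogonal to $Z$.
Then $F(x,b)$ is orthogonal to $Z$, and so it is proper.

Choose $x_1,x_2\in B(x,b)$ with $d_Y(\Pi x_1,\Pi x_2)>4E$. Since
$d_Z(x,x_i)\leq Eb$, inequality \eqref{gate} forces
$d_Z(\Pi x,\Pi x_i)\leq E$. In particular $Y\neq Z$, and
$d_Z(x_i,\Pi x_i)>E$ for $i=1,2$. By \eqref{cut} it remains to show that
the boundary of neither domain cuts the other.

Suppose $\partial Z$ cuts $Y$. By (M1) and (M2) the geodesics
$[x_1,\Pi x_1]_Y$ and $[x_2,\Pi x_2]_Y$ come within $3E$ of each other.
But by \eqref{gate} and the triangle inequality, their distance is at
least $d_Y(\Pi x_1,\Pi x_2)-E>3E$.

Suppose $\partial Y$ cuts $Z$. By \eqref{gate} we have $d_Y(x_1,x_2)>E$.
So (M1) and (M2) show that $[x_1,x_2]_Z$ and $[\Pi x_1,\Pi x_2]_Z$ come
within $3E$ of each other. The first lies within $2Eb$ of $\pi_Zx$, and
the second lies within $2E$ of $\pi_Z(\Pi x)$. Hence
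$d_Z(x,\Pi x)\leq 2Eb+5E<M$, a contradiction.
\end{proof}

The next lemma plays the role of the bounded projection lemma in
\cite[Section 2]{scl}. Its bounds do not depend on the radius $b$.

\begin{lemma}\label{bounded}
Let $F=F(x,b)$.
\begin{enumerate}[(i)]
\item The set $\Pi(B(x,b))$ has $d_{F^\perp}$-diameter at most
$\theta(4E)$.
\item Suppose that also $F=F(x',b')$, and that $d_F(\Pi x,\Pi x')$ and
$d_{F^\perp}(\Pi x,\Pi x')$ are at most $u$. Then
$$d(\Pi x,\Pi x')\leq\omega(u):=\theta(\theta(u)+20E).$$
\end{enumerate}
\end{lemma}

\begin{proof}
A domain nested in $F^\perp$ does not belong to $\cY(x,b)$, so (i) follows
from (M3).

For (ii) we bound $d_Y(\Pi x,\Pi x')$ for every domain $Y$. If $Y$ is
nested in $F$ or in $F^\perp$, the bound is $\theta(u)$. Otherwise
$\partial F$ cuts $Y$, by \eqref{cut}, and $Y$ fails to be orthogonal to
some $Y_0\in\cY(x,b)$. As $Y$ is not nested in $Y_0$, the multicurve
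$\partial Y_0$ cuts $Y$ as well.

Choose $x_1,x_2\in B(x,b)$ with $d_{Y_0}(\Pi x_1,\Pi x_2)>4E$. By (M2),
$\pi_Y(\partial Y_0)$ is within $E$ of $[\Pi x_1,\Pi x_2]_Y$. This
geodesic lies within $8E$ of $\pi_Y(\Pi x)$, because $Y\notin\cY(x,b)$.
Since $\partial Y_0\cup\partial F$ is a multicurve, (M1) shows that every
point of $\pi_Y(\partial F)$ is within $10E$ of $\pi_Y(\Pi x)$. The same
holds for $x'$, so $d_Y(\Pi x,\Pi x')\leq 20E$. Now apply (M3) to the
system $\{\Sigma\}$.
\end{proof}

\subsection{Thinning measures}

\begin{prop}\label{thin}
For every $K$ there is $K'\geq 1$ with the following property. For each
system $W$ there is a map $\mu\mapsto T_W\mu\in\Prob(X)$, defined on the
measures $\mu\in\Prob(X)$ whose support has $d_W$-diameter at most $K$,
such that
\begin{enumerate}[(a)]
\item $T_W\mu$ has at most $v(W)+1$ atoms,
\item every atom of $T_W\mu$ is within $d_W$-distance $K'$ of every atom
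of $\mu$, and
\item $\|T_W\mu-T_W\mu'\|\leq K'\|\mu-\mu'\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma=\Gamma_W$. Choose a quasi-isometry $e:(X,d_W)\to\Gamma$ and a
quasi-inverse $e'$, both with uniform constants. Let $P$ be a Rips complex
of $\Gamma$, whose points we view as measures on $\Gamma$. Take its
parameter so large that $e_*\mu$ and $e_*\mu'$ lie in one simplex whenever
$\mu,\mu'$ are as in the statement and share an atom. The action of
$\Gamma$ on $P$ is cocompact, and it is free because $\Gamma$ is
torsion-free.

Let $\mathcal E$ be the universal cover of a finite simplicial classifying
space for $\Gamma$ of dimension $v(W)$. Since $\mathcal E$ is
contractible, there is an equivariant map $f:P\to\mathcal E$. We may take
$f$ to be simplicial on an equivariant subdivision of $P$. Choose an
equivariant map from the vertices of $\mathcal E$ to $\Gamma$, and extend
it affinely to $f':\mathcal E\to\Prob(\Gamma)$. Define
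$$T_W\mu=e'_*\,f'f(e_*\mu).$$

Pushing forward increases neither norms nor numbers of atoms, so (a)
holds. By cocompactness, $f'f$ moves supports a bounded distance and is
Lipschitz on the simplices of $P$ with a common constant. This gives (b),
and also (c) when $\mu$ and $\mu'$ share an atom. If they do not, then
$\|\mu-\mu'\|=2$ and (c) is automatic. The constant $K'$ can be chosen
independently of $W$, since only finitely many groups $\Gamma$ occur.
\end{proof}

\section{Asymptotic dimension of mapping class groups}

\begin{thm}\label{main}
If $\xi(\Sigma)\geq 1$ then
$v(\Sigma)\leq\asdim MCG(\Sigma)\leq v(\Sigma)+2\xi(\Sigma)$.
\end{thm}

\begin{proof}
The lower bound is the inequality $\operatorname{cd}\leq\asdim$ for groups
with a finite classifying space \cite{Dr}, applied to $\Gamma_\Sigma$.

We prove the upper bound by induction on $\xi(\Sigma)$. Each member of a
proper system is an annulus or has smaller complexity than $\Sigma$. When
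$\xi(\Sigma)=1$ only annuli occur, so no separate base case is needed. By
induction and Proposition \ref{facts}(ii),
\begin{equation}\label{induction}
\asdim\Gamma_F\leq v(F)+\rk F\qquad\text{for every proper system $F$.}
\end{equation}

Put $m=2\xi(\Sigma)$ and $n=v(\Sigma)+m-1$. By Lemma \ref{count}(i), the
rank of a proper system belongs to $\{0,\dots,m-1\}$. Fix integers
$L,r\geq 1$. We will cover each {\it slab} $X_t=h^{-1}[t,t+L]$ by $n+1$
sets whose $r$-chains are bounded independently of $t$. The Hurewicz
theorem then gives $\asdim X\leq n+1$, as required.

\medskip
{\bf Step 1: constants.} The order of the choices matters. Those in (1)
and (2) do not depend on $r$.

(1) Let $K_0=\theta(4E)$. Given $K_k$, apply Proposition \ref{thin} with
$K=2K_k$ to obtain a constant $K_k'$ and maps $T_W^k$. Put
$K_{k+1}=\theta(\theta(K_k+K_k'))$. Finally, let
$\Lambda=1+2m+\max_{k<m}K_k'$.

(2) Order the disjoint union $I$ of $X$ and the set of all systems in any
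way, and use it to define $\mathcal W_n$. Let $\alpha_m=1$. For
$k=m-1,\dots,0$ in turn, apply Lemma \ref{grid} with $\eta=\alpha_{k+1}/2$.
This yields a number $\lambda_k$ and sets
$\mathcal D_k^1,\dots,\mathcal D_k^{n+1}$ covering $\mathcal W_n$. Put
$$\alpha_k=\min\Bigl\{\frac{\lambda_k}{6\Lambda},\
\frac{\alpha_{k+1}}{8\Lambda},\ \frac1{4m}\Bigr\}.$$

(3) Let $s_0=\theta(2E)r$. Suppose $s_k$ has been chosen, with $k<m$. By
\eqref{induction}, (M3) and Proposition \ref{facts}(i), there is $B_k$
such that each system $F$ of rank $k$ admits a map $\phi_F:X\to\Prob(X)$
with the following properties:
\begin{itemize}
\item $\phi_F(x)$ has at most $v(F)+k+1$ atoms, all within $d_F$-distance
$B_k$ of $x$;
\item $\|\phi_F(x)-\phi_F(x')\|\leq\lambda_k/2$ whenever
$d_F(x,x')\leq 3Es_k$.
\end{itemize}
Put $s_{k+1}=4s_k+\omega(2B_k+2K_{k+1})$.

(4) By \cite{bbf}, $\asdim X$ is finite. So there are an integer $R\geq r$
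and measures $\nu_x\in\Prob(X)$, supported in $B(x,R)$, such that
$\|\nu_x-\nu_{x'}\|\leq\alpha_0/2$ whenever $d(x,x')\leq r$. We place no
restriction on the number of atoms of $\nu_x$. Choose integers
$\beta\geq 8mr/\alpha_0$ and $D\geq D(R+\beta)$, the latter as in Lemma
\ref{proper}.

By Lemma \ref{height}, the slabs with $t\leq D$ all lie in one bounded
set, so we may assume $t>D$. Let $H=H_{t-D}$, with gate $\Pi$. For
$x\in X_t$ the same lemma gives
\begin{equation}\label{displacement}
d(x,H)\geq D\qquad\text{and}\qquad d(x,\Pi x)\leq\rho(D+L).
\end{equation}
Hence $F(x,b)$ is proper for $x\in X_t$ and $b\leq R+\beta$.

\medskip
{\bf Step 2: the competing systems.} For $x\in X_t$ let $y(x)$ be the
distribution of $F(x,b)$ when $b$ is uniform in $\{R+1,\dots,R+\beta\}$.
By \eqref{monotone} and Lemma \ref{count}(i), the atoms of $y(x)$ are
nested and have distinct ranks. Write $F_k(x)$ for the atom of rank $k$,
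if there is one, and $w_k(x)$ for its mass. Set $w_k(x)=0$ if there is
none. Let $y_k(x)$ be the restriction of $y(x)$ to the systems of rank at
least $k$. Thus $y_0=y$ and $y_m=0$.

Suppose $x,x'\in X_t$ and $d(x,x')\leq r$. Then
$$F(x,b-r)\sqsubseteq F(x',b)\sqsubseteq F(x,b+r).$$
As $b$ increases, $F(x,b)$ changes at most $m$ times. So
$F(x,b)=F(x',b)$ for all but at most $2mr$ of the $\beta$ values of $b$,
and
\begin{equation}\label{yslow}
\|y(x)-y(x')\|\leq 4mr/\beta\leq\alpha_0/2.
\end{equation}

\medskip
{\bf Step 3: averaging the gate.} For $x\in X_t$ we define measures
$\mu_0(x),\dots,\mu_m(x)$ on $X$. Start with $\mu_0(x)=\Pi_*\nu_x$. Put
$\chi_k(x)=\min\{1,mw_k(x)\}$ and
$$\mu_{k+1}(x)=(1-\chi_k(x))\,\mu_k(x)+\chi_k(x)\,
T^k_{F_k(x)^\perp}\mu_k(x),$$
where the second term is omitted if $w_k(x)=0$. The first claim shows that
this makes sense.

\medskip
{\bf Claim 1.} If $F$ is an atom of $y(x)$ of rank at least $k$, then the
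atoms of $\mu_k(x)$ are within $d_{F^\perp}$-distance $K_k$ of $\Pi x$. If
$F=F_k(x)$, then $T^k_{F^\perp}\mu_k(x)$ is defined, and its atoms are
within $d_{F^\perp}$-distance $K_{k+1}$ of $\Pi x$.

\medskip
{\it Proof of Claim 1.} For $k=0$ the first statement is Lemma
\ref{bounded}(i). Assume it for $k$. If $w_k(x)=0$ there is nothing more
to check. Otherwise let $W=F_k(x)^\perp$. The support of $\mu_k(x)$ has
$d_W$-diameter at most $2K_k$, so $T_W^k\mu_k(x)$ is defined. Its atoms
are within $d_W$-distance $K_k+K_k'\leq K_{k+1}$ of $\Pi x$, which proves
the second statement.

If $F$ is an atom of $y(x)$ of rank greater than $k$, then
$F^\perp\sqsubseteq W$. Using (M3) twice, the same atoms are within
$d_{F^\perp}$-distance $\theta(\theta(K_k+K_k'))=K_{k+1}$ of $\Pi x$. This
gives the first statement for $k+1$.

\medskip
For $0\leq k\leq m$ define a pseudo-metric on $X_t$ by
$$\delta_k(x,x')=\|y_k(x)-y_k(x')\|+\|\mu_k(x)-\mu_k(x')\|.$$

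\medskip
{\bf Claim 2.} We have $\delta_{k+1}\leq\Lambda\delta_k$. Moreover, if
$d(x,x')\leq r$ then $\delta_k(x,x')\leq\alpha_k$.

\medskip
{\it Proof of Claim 2.} Write $a=\|y_k(x)-y_k(x')\|$ and
$a'=\|\mu_k(x)-\mu_k(x')\|$. Clearly $\|y_{k+1}(x)-y_{k+1}(x')\|\leq a$.

Suppose first that $F_k(x)$ and $F_k(x')$ exist and are equal. Then
$|\chi_k(x)-\chi_k(x')|\leq ma$, and Proposition \ref{thin}(c) gives
$$\|\mu_{k+1}(x)-\mu_{k+1}(x')\|\leq(1+K_k')a'+2ma.$$
In every other case $w_k(x)+w_k(x')\leq a$. Since
$\|\mu_{k+1}-\mu_k\|\leq 2mw_k$ at both points, the left side is then at
most $a'+2ma$. This proves the first assertion.

If $d(x,x')\leq r$, then $\delta_0(x,x')\leq\alpha_0$ by \eqref{yslow} and
the choice of $\nu_x$. Hence
$\delta_k(x,x')\leq\Lambda^k\alpha_0\leq\alpha_k$.

\medskip
{\bf Step 4: the cover.} The sets
$$V_k=\{x\in X_t\mid w_k(x)\geq 1/m\},\qquad 0\leq k<m,$$
cover $X_t$. For $x\in V_k$ and $F=F_k(x)$ consider the triple
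$$z_k(x)=\bigl(y_{k+1}(x),\ \mu_{k+1}(x),\ \phi_F(\Pi x)\bigr).$$
Here $\chi_k(x)=1$, so $\mu_{k+1}(x)=T^k_{F^\perp}\mu_k(x)$ has at most
$v(F^\perp)+1$ atoms. The weight $y_{k+1}(x)$ has at most $m-1-k$ atoms.
By Lemma \ref{count}(ii), the number of breakpoints of $z_k(x)$ is at most
\begin{equation}\label{telescope}
(m-1-k)+v(F^\perp)+(v(F)+k)\leq m-1+v(\Sigma)=n.
\end{equation}
Thus $z_k(x)\in\mathcal W_n$. For $c=1,\dots,n+1$ put
$$U_k^c=\{x\in V_k\mid z_k(x)\in\mathcal D_k^c\},\qquad
U^c=U_0^c\cup\dots\cup U_{m-1}^c.$$
The $n+1$ sets $U^c$ cover $X_t$.

\medskip
{\bf Claim 3.} For $0\leq k\leq m$, an $r$-chain in $\bigcup_{j<k}U_j^c$
has $\delta_k$-diameter at most $\alpha_k$, and its image under $\Pi$ has
diameter at most $s_k$.

\medskip
{\it Proof of Claim 3.} The statement is vacuous for $k=0$. Assume it for
some $k<m$, and consider an $r$-chain in $\bigcup_{j\leq k}U_j^c$. Call a
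term {\it marked} if it lies in $U_k^c$. The inductive hypothesis applies
to every run of unmarked terms. If no term is marked, we are done by Claim
2, so assume that some term is.

One step of the chain has $\delta_k$-length at most $\alpha_k$, by Claim
2, and it moves the gate by at most $s_0\leq s_k$. So successive marked
terms $x,x'$ satisfy
$$\delta_k(x,x')\leq 3\alpha_k\qquad\text{and}\qquad
d(\Pi x,\Pi x')\leq 3s_k.$$
Both lie in $V_k$ and $3\alpha_k<1/m$, so $F_k(x)=F_k(x')$. Therefore
$F_k$ takes a single value $F$ on all the marked terms. Also
$d_F(\Pi x,\Pi x')\leq 3Es_k$, and hence
$$\|z_k(x)-z_k(x')\|=\delta_{k+1}(x,x')+\|\phi_F(\Pi x)-\phi_F(\Pi x')\|
\leq 3\Lambda\alpha_k+\frac{\lambda_k}2\leq\lambda_k.$$
So $z_k$ sends the marked terms to a $\lambda_k$-chain in
$\mathcal D_k^c$. This chain has diameter at most $\alpha_{k+1}/2$.

Now let $x,x'$ be any two marked terms. We have just shown that
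$\delta_{k+1}(x,x')\leq\alpha_{k+1}/2$. Since $\alpha_{k+1}/2<2$, the
probability measures $\mu_{k+1}(x)$ and $\mu_{k+1}(x')$ share an atom, and
so do $\phi_F(\Pi x)$ and $\phi_F(\Pi x')$. By Claim 1 and the choice of
$\phi_F$,
$$d_{F^\perp}(\Pi x,\Pi x')\leq 2K_{k+1}\qquad\text{and}\qquad
d_F(\Pi x,\Pi x')\leq 2B_k.$$
Lemma \ref{bounded}(ii) now gives
$d(\Pi x,\Pi x')\leq\omega(2B_k+2K_{k+1})$.

Finally, for each unmarked term there is a marked term at
$\delta_k$-distance at most $2\alpha_k$, whose gate is at most $2s_k$ from
the gate of the given term. So the whole chain has $\delta_{k+1}$-diameter
at most
$$\alpha_{k+1}/2+4\Lambda\alpha_k\leq\alpha_{k+1},$$
and its image under $\Pi$ has diameter at most
$\omega(2B_k+2K_{k+1})+4s_k=s_{k+1}$. This proves Claim 3.

\medskip
By Claim 3 with $k=m$ and by \eqref{displacement}, every $r$-chain in
$U^c$ has diameter at most $s_m+2\rho(D+L)$. This number does not depend
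on $t$, and the proof is complete.
\end{proof}

\begin{remark}
The excess $2\xi$ has two sources. One dimension is spent on the height
function. The others are spent in \eqref{telescope} on the weights
$y_{k+1}$. These keep a chain associated with a small system from linking
regions associated with two different larger systems. We do not know how
to avoid either cost, so the equality $\asdim=\vcd$ remains open for
$g\geq 3$.
\end{remark}

\subsection{Punctures and subgroups}\label{consequences}

\begin{proof}[Proof of Theorem B]
For closed surfaces the first statement is Theorem \ref{main}. If $p\geq1$,
the Birman exact sequences build the pure mapping class group from that of
the closed surface by one extension with kernel a closed surface group,
followed by $p-1$ extensions with free kernel. These kernels have
asymptotic dimension $2$ and $1$ respectively. By Proposition
\ref{facts}(ii),
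$$\asdim MCG(\Sigma)\leq(10g-11)+2+(p-1)=(4g+p-4)+(6g-6).$$

In the second statement, the upper bound is inherited from $MCG(\Sigma)$.
The Torelli group contains the Dehn twists in $2g-3$ disjoint,
non-isotopic separating curves. The handlebody group contains the Dehn
twists in a pants decomposition made of $3g-3$ meridians. Thus both groups
contain $\Z^{2g-3}$, whose asymptotic dimension is $2g-3$.
\end{proof}

\end{document}
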